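\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\G}{{\rm G}}
\newcommand{\height}{{\rm H}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Nm}{\operatorname{N}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{A sharp Khintchine theorem for simple algebraic groups}
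\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exact analogues of the theorems of Khintchine and Jarn\'ik for approximation by rational points, and by $S$-integral points, on every simply connected almost simple group over a number field. This removes from a theorem of Ghosh, Gorodnik and Nevo both the loss caused by non-tempered automorphic representations and the $\epsilon$ in the exponent. No bound towards the Ramanujan conjecture is used. We estimate the pair correlation of rational points by counting conjugacy classes, and the rational points in each class.
\end{abstract}
\maketitle

\section{Introduction}

Let $\psi$ be a nonincreasing positive function. If $\sum_q\psi(q)^d$ converges, then by the Borel--Cantelli lemma almost no $x\in\R^d$ satisfies $\|x-p/q\|\le\psi(q)/q$ infinitely often. Khintchine proved that almost every $x$ does so when the series diverges, and Jarn\'ik found the corresponding dichotomy for Hausdorff measures. Lang \cite{Lang} asked for such results when a point of a homogeneous variety is approximated by the rational points of that variety. In this paper we establish both dichotomies for simple groups.

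Let $K$ be a number field and $V_K$ its set of places. We normalise $|\cdot|_v$ as the module of $K_v$, and write $\|\cdot\|_v$ for the maximum norm and $q_v$ for the size of the residue field. Let $\G\subset{\rm GL}_n$ be a connected, simply connected, absolutely almost simple $K$-group of dimension $d$, with the height
$$\height(z)=\prod_{v}\max(1,\|z\|_v).$$
For a nonempty $S\subset V_K$, let $G_S$ be the restricted product of the groups $G_v=\G(K_v)$, $v\in S$, and put $S^c=V_K\setminus S$. Let $\Psi=(\psi_v)_{v\in S}$ be nonincreasing functions $\R^+\to(0,1]$, almost all equal to $1$, and put $\psi_S=\prod_v\psi_v$.

\begin{Def}
The set $\cW(\Psi)$ consists of those $x\in G_S$ for which infinitely many $z\in\G(K)$ satisfy $\|x_v-z\|_v\le\psi_v(\height(z))$ for all $v\in S$.
\end{Def}

By the Borel--Cantelli lemma, $\cW(\Psi)$ is null if the series
\begin{equation}\label{series}
\sum_{z\in\G(K)\cap D}\psi_S(\height(z))^{d}
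\end{equation}
converges for all bounded $D\subset G_S$. Ghosh, Gorodnik and Nevo \cite[Th.~1.5]{GGN} obtained a partial converse: $\cW(\Psi)$ has full measure if the series still diverges when $d$ is replaced by some $\alpha>\mathfrak qd/2$. Here $\mathfrak q\ge2$ is the integrability exponent of the automorphic representation of $G_{S^c}$. (They do not square the absolute value at complex places. Our proofs work with either convention.) For many groups $\mathfrak q>2$, and even $\mathfrak q=2$ does not give $\alpha=d$. Our main result is the full converse.

\begin{Theorem}\label{main1}
Suppose that $S$ or $S^c$ is finite. If \eqref{series} diverges for some bounded $D\subset G_S$, then $\cW(\Psi)$ has full measure in $G_S$. Otherwise it has measure zero.
\end{Theorem}

The proof shows that the divergence is equivalent to that of $\int_{G_{S^c}}\psi_S(\height(g))^d\,dg$.

\begin{example}
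Consider the approximation of $x\in{\rm SL}_n(\R)$ by $z\in{\rm SL}_n(\Z[1/p])$. The inequality $\|x-z\|\le\psi(\height(z))$ has infinitely many solutions for almost all or for almost no $x$, according as
$$\sum_{k\ge1}p^{kn(n-1)}\psi(p^k)^{n^2-1}$$
diverges or converges. For $\psi(h)=h^{-\tau}$ divergence means $\tau\le n/(n+1)$. When $n\ge3$ one has $\mathfrak q=2(n-1)$, so \cite{GGN} covers the range $\tau<n/(n^2-1)$.
\end{example}

For a general set $S$ the hypothesis has to be stable under rescaling of the height. Let $\sigma\le1$ be the abscissa of convergence of $\sum_{v\in S^c}q_v^{-s}$. By \emph{type $C$} we mean type $C_r$ with $r\ge1$, which includes $A_1$ and $B_2$.

\begin{Theorem}\label{main2}
Let $S$ be arbitrary and $\alpha\ge d$. Suppose that for some bounded $D\subset G_S$,
\begin{equation}\label{div}
\sum_{z\in\G(K)\cap D}\psi_S(c\,\height(z))^{\alpha}=\infty\quad\text{for every }c\ge1.
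\end{equation}
If $\G$ has type $C$, $S$ is infinite and $\sigma=1$, suppose also that $\alpha>d$. Then $\cW(\Psi)$ has full measure in $G_S$.
\end{Theorem}

Thus the exponent $d$ is critical in all cases. We have not decided the endpoint $\alpha=d$ in the one case singled out in the theorem.

The constant $c$ cannot be omitted. Take ${\rm SL}_2$ over $\Q$, and let $S^c$ consist of $2$ and the primes in the intervals $[Q_k,2Q_k]$, where $Q_k$ grows very fast. Let $\psi_\infty=Q_k^{-3/4}$ on $(4Q_{k-1},4Q_k]$, and let the other $\psi_v$ be $1$. Among the points with $S^c$-denominators and height at most $4Q_k$, there are $Q_k^{3+o(1)}$ with $\|z\|_\infty\le2$, but only $Q_k^{2+o(1)}$ with $4<\|z\|_\infty<7$. So \eqref{div} holds with $c=1$ for all $\alpha<4$, while almost no integral $x$ with $5<\|x_\infty\|_\infty<6$ is approximable.

We also obtain the analogue of Jarn\'ik's theorem. Let $S'\subset S$ be finite and nonempty, and let it contain the Archimedean places of $S$. Put $r_v=2$ for complex $v$ and $r_v=1$ otherwise, and give $G_{S'}$ the metric $\max_v\|x_v-y_v\|_v^{1/r_v}$. Let $\Gamma$ be the group of $z\in\G(K)$ that are integral at $S\setminus S'$.

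\begin{Theorem}\label{main3}
Suppose that $S$ or $S^c$ is finite, $\psi:\R^+\to(0,1]$ is nonincreasing, and $0<s<d\sum_{v\in S'}r_v$. Consider the set of $x\in G_{S'}$ that lie within $\psi(\height(z))$ of infinitely many $z\in\Gamma$. If $\sum_{z\in\Gamma\cap D}\psi(\height(z))^s$ diverges for some bounded $D\subset G_{S'}$, this set has infinite Hausdorff $s$-measure in every nonempty open set. Otherwise its $s$-measure is zero.
\end{Theorem}

\vspace{0.2cm}

Exact intrinsic Khintchine theorems were known for the rational points of quadrics \cite{FKMS} and of flag varieties \cite{dS} over $\Q$. These contain certain groups of type $C$ as open subsets. Optimal exponents, without the endpoint, have been deduced from density theorems for automorphic forms. Jana and Kamber \cite{JK} and Assing and Jana \cite{AJ} treat ${\rm SL}_n(\Z[1/p])$ acting on ${\rm SL}_n(\R)/{\rm SO}_n(\R)$, and Fr\k{a}czyk, Gorodnik and Nevo \cite{FGN} treat quaternionic lattices. The case of the group ${\rm SL}_n(\R)$ itself is raised as a problem in \cite{JK}. Unlike \cite{GGN}, we consider only group varieties.

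Our proof rests on an upper bound of the right order for the number of close pairs of rational points (Theorem \ref{pair}). Let $r$ be the rank of $\G$ and $d=2m_0+r$. Among $R$ points, the pairs at distance $\eps$ whose ratio lies in a given conjugacy class of dimension $2m$ number at most about $R\eps^m$. The regular classes are lattice points in an affine space of dimension $r$, and about $R\eps^{m_0+r}$ of them occur. The product is the expected $R^2\eps^d$. Most of the work goes into making this uniform, removing the factors $R^{o(1)}$, and controlling the singular classes.

Replacing spectral bounds by lattice point counts is an idea of Sarnak and Xue \cite{SX}. Conjugacy classes are counted for this purpose in \cite{FHMM} for quaternion algebras, and a mass formula is applied to pair correlation on the sphere in \cite{BRS}. Summing over the Steinberg base was proposed in \cite{FLN}. Uniform bounds for semisimple orbital integrals, which lose a power of $q_v$, were proved in \cite{ST}.

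\section{Notation}

Fix a finite Galois extension $K_1/K$ that splits $\G$, and a Chevalley model over $K_1$. Fix also representatives in $\G(K_1)$ of the unipotent classes of the standard Levi subgroups. We write $\Phi$, $W$, $\omega_i$, $\rho$, $\theta^\vee$ and $h^\vee$ for the root system, the Weyl group, the fundamental weights, their sum, the coroot of the highest root and the dual Coxeter number. Thus $m_0=|\Phi^+|$ and $\rho(\theta^\vee)=h^\vee-1$. We extend $|\cdot|_v$ to $\bar K_v$. The operator norm of $g$ in the representation of highest weight $\omega$ is $\|g\|_\omega$.

Let $\Sigma$ be a large finite set of places, containing the Archimedean ones, outside which all fixed data have good reduction. Implied constants are uniform in $v$. The letters $A$ and $\eta$ denote large and small positive constants, which may change from line to line. Put $q_v=2$ for Archimedean $v$, and $\lg_vZ=2+\log^+Z/\log q_v$.

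The orbit sums $\chi_i=\sum_{\nu\in W\omega_i}e^\nu$ are coordinates on the affine space $\fc$ of semisimple classes. The Galois group permutes them. The discriminant $\Delta=\prod_{\alpha\in\Phi}(1-\alpha)$ is a polynomial in the $\chi_i$ with highest term $\pm\prod\chi_i^2$.

Let $U_v\subset G_v$ be a good maximal compact subgroup, equal to $\G(O_v)$ and of volume $1$ for $v\notin\Sigma$. The Cartan projection $\mathbf a(g)$ is a dominant vector with $\log\|g\|_\omega=\omega(\mathbf a(g))+O(1)$, and the error vanishes for $v\notin\Sigma$. We partition $G_v$ into \emph{cells} $B_{\lambda_v}$, on which $\mathbf a=\lambda_v+O(1)$. They are the double cosets of $U_v$ for finite $v$, and the preimages of unit cubes for Archimedean $v$. A cell has volume $\asymp e^{2\rho(\lambda_v)}$. For $v\notin\Sigma$ we have $\mathbf a=\lambda_v$ on the cell, and the volume is $e^{2\rho(\lambda_v)}$ times a factor between $1$ and $1+O(1/q_v)$.

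The cells of $G_{S^c}$ are the products $B_\lambda=\prod_vB_{\lambda_v}$. Put $V_\lambda=\vol B_\lambda$ and $\rho(\lambda)=\sum_v\rho(\lambda_v)$. Let $\rad\lambda$ be the product of the $q_v$ with $v\notin\Sigma$ and $\lambda_v\ne0$. Every nonzero dominant element of the coroot lattice dominates $\theta^\vee$, so
\begin{equation}\label{rad}
\sum_v\omega_i(\lambda_v)\ge\omega_i(\theta^\vee)\log\rad\lambda .
\end{equation}
We set $N_\lambda=\rad\lambda$, except in type $C$. There we fix a small $\delta>0$, on which constants may depend, and set $N_\lambda=\min(\rad\lambda,e^{(1-\delta)\rho(\lambda)/r})$.

Until Section \ref{sec:h}, $S'$ is a fixed finite nonempty set with $S\cap\Sigma\subset S'\subset S$. For radii $\epsilon_v$ below a small constant, let
$$O_\epsilon=\prod_{v\in S'}\{\|g-1\|_v\le\epsilon_v\}\times\prod_{v\in S\setminus S'}U_v,\qquad\eps=\prod_{v\in S'}\epsilon_v .$$
Then $\vol O_\epsilon\asymp\eps^d$. Given two cells, we put $\mu_v=-w_0\lambda_v+\lambda'_v$ (and $\mu_v=0$ for $v\in S$), and
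$$R=e^{\rho(\lambda)+\rho(\lambda')},\qquad f(g)=\prod_vf_v(g_v)=1_{O_\epsilon}(g_S)\,\vol(B_\lambda\cap B_{\lambda'}g_{S^c}^{-1}).$$
Then $R^2\ll V_\lambda V_{\lambda'}\ll R^{2+o(1)}$. Our estimates are trivial for bounded $R$, so we take $R$ large. At Archimedean $v$, let $f_v^+$ be the supremum of the conjugates of $f_v$ by a fixed compact neighbourhood of the identity. At other places $f_v^+=f_v$.

We call $\gamma\in\G(K)$, its class and its image in $\fc$ \emph{admissible} if $f(\gamma)\ne0$. Such a $\gamma$ has height at most $R^A$. It is the exponential of a small element at a place of $S'$. Hence $\gamma=xsux^{-1}$, where the centraliser $L$ of $s$ is a standard Levi subgroup, $s\in Z(L)^\circ$, and $u\in L$ is one of the chosen unipotents. There are finitely many pairs $(L,u)$. After stratifying $\G$, we may therefore take $x$ and $s$ to be values at $\gamma$ of finitely many fixed algebraic functions. So they have height at most $R^A$, and generate a field of bounded degree and discriminant at most $R^A$.

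A point of the class of $su$ is \emph{good} at $v\notin\Sigma$ if $s$ is integral, $|\alpha(s)-1|_v=1$ for all $\alpha\notin\Phi_L$, and the point is conjugate to $su$ by an integral element of $\G(\bar K_v)$. Its centraliser is then smooth over $O_v$. The product of the $q_v$ at which an admissible $\gamma$ is not good is at most $R^A$.

\section{Orbital integrals}

We need bounds that are uniform in the place and in the class. A class has convenient coordinates only over an extension of $K_v$, and the next two lemmas allow us to use them. The first is a variant of the volume bounds of Serre and Oesterl\'e \cite{Oe}. In both, $X$ is a smooth $K_v$-variety of dimension $k$ and bounded degree, and $E/K_v$ is an extension of bounded degree and ramification index $e$.

\begin{Lemma}\label{crofton}
Let $y_1,\dots,y_k$ be rational functions of bounded degree on $X_E$. Measure subsets of $X(K_v)$ with $|dy_1\wedge\dots\wedge dy_k|$.
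\begin{enumerate}
\item[(i)] The set $\{|y_i|\le\beta_i,\ 1\le i\le k\}$ has measure $\ll\prod\beta_i$.
\item[(ii)] Let $v\notin\Sigma$, and let $h\in O_E[y]$ have bounded degree and a unit coefficient. Then $\{|y_i|\le1,\ |h|<1\}$ has measure $\ll q_v^{-1/e}$.
\item[(iii)] If moreover $h$ has degree at most one in each variable, and $\beta\in|E^\times|\cap[1/q_v,1]$, then $\{|y_i|\le1,\ |h|\le\beta\}$ has measure $\ll\beta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $y_i=\sum_jb_{ij}y_{ij}$, where the $y_{ij}$ are defined over $K_v$ and $(b_{ij})_j$ is an $O_v$-basis of the disc of radius $\beta_i$ in $E$. (For Archimedean $v$ use an orthogonal basis.) On our set $|y_{ij}|\le1$. Expand the form. By B\'ezout's theorem, each $|dy_{1j_1}\wedge\dots\wedge dy_{kj_k}|$ gives the set bounded measure. This proves (i).

For (ii) and (iii) we use induction on the degree. If $h$ has constant reduction there is nothing to prove. Otherwise some derivative, say $h_1=\partial h/\partial y_1$, has a unit coefficient. In (ii), apply (i) to $(h,y_2,\dots,y_k)$ where $|h_1|=1$, and the induction hypothesis elsewhere. In (iii), the part where $|h_1|\le\beta$ is covered by induction. Choose $b\in E$ with $|b|=\beta$. On each of the boundedly many sets $|h_1|=\beta'>\beta$, the measure is $\beta/\beta'$ times the measure attached to $(h/b,y_2,\dots,y_k)$. The latter is $\ll\beta'$ by induction, since $h_1$ does not involve $y_1$.
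\end{proof}

\begin{Lemma}\label{transfer}
Fix a smooth $K_1$-variety $Y$, a nowhere vanishing top form $\omega$ and a morphism $F$ from $Y$ to an affine space. Put $\|F\|=\max(1,|F_i|)$. Suppose that $\|F\|^{-1-\eta}|\omega|$ is integrable over every $p$-adic field containing $K_1$, for every $\eta>0$. If $X_E$ is identified with $Y_E$ by a birational map of bounded degree, then
$$\int_{X(K_v)\cap\{\|F\|\le Z\}}\|F\|^{-1}|\omega|\ll(\lg_vZ)^k .$$
Let $v\notin\Sigma$ and $Z=1$. Then the points that reduce to the boundary of $Y$, or to a given hypersurface of bounded degree, contribute $\ll q_v^{-1/e}$.
\end{Lemma}

\begin{proof}
Choose a smooth compactification with normal crossing boundary on which $F$ extends to a map to projective space. It has finitely many charts in which
$$|\omega|\asymp\prod|y_i|^{a_i}\,\Bigl|\bigwedge dy_i/y_i\Bigr|,\qquad\|F\|^{-1}\asymp\prod|y_i|^{b_i},\qquad b_i\ge0 .$$
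Every $\bar K_v$-point lies in the part of a chart where the $y_i$ are bounded and these comparisons hold. For $v\notin\Sigma$ the constants are $1$. Apply the hypothesis over a field where every boundary component has smooth points. It gives $a_i+b_i\ge0$, and $a_i\ge1$ if $b_i=0$.

Split the domain according to the sizes $\beta_i$ of the $y_i$ (dyadically for Archimedean $v$). By Lemma \ref{crofton}(i), each piece contributes $\ll\prod\beta_i^{a_i+b_i}$. If $b_i=0$, the sum over $\beta_i$ is geometric. If $b_i>0$, then $\beta_i\gg1/Z$ takes $O(\lg_vZ)$ values. For the last statement, note that $|\omega|\le|dy_1\wedge\dots\wedge dy_k|$ where $\|F\|=1$, and use Lemma \ref{crofton}(ii).
\end{proof}

Let $C$ be the geometric class of $su$, and $\cO$ the class of $u$ in $L$. We write $\dim C=2m$ and $\dim\cO=2m_u$, so that $m=m_0-|\Phi_L^+|+m_u$. The Killing form defines a volume form $\omega_{\G/L}$ and, through the logarithm, the Liouville form $\omega_\cO$. On $C=\G\times^Ls\cO$ put
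$$\omega_C=\det(1-{\rm Ad}\,s\,|\,\mathfrak g/\mathfrak l)^{1/2}\,\omega_{\G/L}\wedge\omega_\cO .$$
Its square is canonical. So for $C$ defined over $K$, the measures $|\omega_C|_v$ differ from those of a $K$-rational form by constants whose product is $1$. For regular semisimple $C$, the form $\omega_C$ is a fixed multiple of the quotient of the Haar form by $d\chi_1\wedge\dots\wedge d\chi_r$.

\begin{Prop}\label{orb}
Let $C$ be defined over $K_v$, and measure $C(K_v)$ with $|\omega_C|$.
\begin{enumerate}
\item[(i)] $\int_{\|g\|_\rho\le Z}\|g\|_\rho^{-1}\ll(\lg_vZ)^A$. If $C$ is regular semisimple, then $Z$ can be replaced on the right by $Z|\Delta(C)|_v^{-1/2}$.
\item[(ii)] For $v\in S'$, the set $\{\|g-1\|_v\le\epsilon_v\}$ has measure $\ll\epsilon_v^m$.
\item[(iii)] If $su$ is good at $v$, the points of $U_v$ that are not good have measure $\ll1/q_v$.
\item[(iv)] Let $\G$ have type $C$, let $v\notin\Sigma$ and $u=1$. Suppose that the eigenvalues of $s$ other than $1$ are distinct numbers $\tau_1^{\pm1},\dots,\tau_k^{\pm1}$, with $0<k<r$. If $\prod(\tau_i+\tau_i^{-1}-2)$ has odd valuation, then $C\cap U_v$ has measure $\ll q_v^{-1/2}$.
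\end{enumerate}
\end{Prop}

\begin{proof}
Choose a parabolic $P=LN$ with $|\alpha(s)|\le1$ for the roots of $N$, and put $\delta_P=\det({\rm Ad}\,s|\mathfrak n)$. Up to conjugation by a representative of $W$, every $g\in C$ has the form
$$g=\bar n\,nsu'\,\bar n^{-1},\qquad(\bar n,n,u')\in Y=\bar N\times N\times\cO,$$
with $\bar n$ bounded (integral if $v$ is finite). These coordinates are birational of bounded degree over $E=K_vK_1(s)$, and $\omega_C=\pm\delta_P^{-1/2}d\bar n\wedge dn\wedge\omega_\cO$. Let $V^-$ be the lowest $L$-component of the representation of highest weight $\rho$. Then
$$\|g\|_\rho\gg|\delta_P|^{-1/2}\,\|nu'|_{V^-}\| .$$
Here $|\delta_P|^{-1/2}\ge1$, and $|\delta_P|^{-1/2}\gg|\Delta|^{1/2}$ in the regular semisimple case. So (i) follows from Lemma \ref{transfer}, applied to the tensor product of $nu'|_{V^-}$ with the vector of monomials in $\bar n$ up to a large degree.

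We check the hypothesis of that lemma. Take a Cartan decomposition of $u'$ in $L$ and apply $nu'$ to the vector of $V^-$ that $u'$ expands most. The Gindikin--Karpelevich formula gives $\int_N\|nu'|_{V^-}\|^{-1-\eta}dn\ll\|u'\|_{\rho_L}^{-1-\eta}$. It remains to see that $\int_\cO\|u'\|_{\rho_L}^{-1-\eta}$ converges over a fixed $p$-adic field. This is the temperedness of unipotent orbital integrals, which exist by \cite{Rao}. It can be seen as follows. By Howe's conjecture \cite{Cl}, the invariant distributions supported on compact elements span a finite-dimensional space of functionals on the spherical Hecke algebra. By Harish-Chandra's density theorem, regular semisimple orbital integrals span this space. For these integrals the required bound is (i) with $\cO$ trivial, applied to the derived group of $L$.

Near the identity, the logarithm takes $|\omega_C|$ to a measure comparable with the Liouville measure, which is homogeneous of degree $m$. Dilating and applying (i) with bounded $Z$ gives (ii).

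In (iii) the extension $E$ is unramified. Indeed, inertia moves $s$ by elements of $W$ that fix its reduction, and these lie in $W_L$. An integral $g$ is integrally conjugate to $su'$, so it is good unless $u'$ reduces to the boundary of $\cO$. Apply the last part of Lemma \ref{transfer}.

For (iv), let $\xi$ be a primitive Pl\"ucker vector of the image of $g-1$. Then $\wedge^{2k}(g-1)=a\,\xi\langle\xi,\cdot\rangle$. Its trace is $\pm\prod(\tau_i+\tau_i^{-1}-2)$, and it is also $\pm a$ times the square of a Pfaffian. So $a$ is not a unit, and all $2k$-minors of $g-1$ have size at most $1/q_v$. Take for $P$ the stabiliser of an isotropic flag of length $k$. Then, with $J$ the symplectic form on the middle block,
$$ns=\begin{pmatrix}M_1&M_2&*\\0&1&\pm JM_2^tM_1^{-t}\\0&0&M_1^{-t}\end{pmatrix},$$
where $M_1$ is triangular with diagonal $(\tau_i)$. Let $h$ be the minor of $(M_1-1\ \ M_2)$ in columns $2,\dots,k+1$. A unit times $h^2$ is a $2k$-minor of $ns-1$, so $|h|\le q_v^{-1/2}$. The polynomial $h$ has degree at most one in each free entry, and the product of the superdiagonal entries has coefficient $1$. Lemma \ref{crofton}(iii) applies after enlarging $E$.
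\end{proof}

\begin{Lemma}\label{conv}
For $v\in S^c$ we have $f_v^+(g)\ll Z(\lg_vZ)^A$, where $Z=e^{\rho(\mu_v)}/\|g\|_\rho$. Moreover $\|g\|_{\omega_i}\ll e^{\omega_i(\mu_v)}$ on the support, with constant $1$ for $v\notin\Sigma$.
\end{Lemma}

\begin{proof}
The second claim is submultiplicativity. For the first, we may take $g$ to be a dominant element of a minimal Levi subgroup. Then $f_v(g)$ is the volume of the set of $x\in B_{\lambda_v}^{-1}$ with $x^{-1}g\in B_{\lambda'_v}$. Write $x=ynk$ in Iwasawa coordinates, so that $dx=dy\,dn\,dk$. Apply $yn$ and $n^{-1}y^{-1}g$ to highest weight vectors. Up to $O(1)$ at $v\in\Sigma$, this gives
$$0\le\omega_i(-w_0\lambda_v)-\omega_i(y)\le\omega_i(\mu_v-\mathbf a(g)),$$
where $\omega_i(y)$ is the logarithm of the expansion factor. So $y$ lies in a set of volume $\ll(\lg_vZ)^r$. The bound on $\|yn\|_\rho$ and the self-duality of the representation give $\|n^{-1}|_{V^-}\|\ll Z$. By Lemma \ref{transfer} with $Y=N$, such $n$ have volume $\ll Z(\lg_vZ)^A$.
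\end{proof}

Put $J_v(C)=\int_{C(K_v)}f_v^+|\omega_C|$. We have shown that
\begin{equation}\label{J}
J_v(C)\ll e^{\rho(\mu_v)}(\lg_ve^{\rho(\mu_v)})^A\quad(v\notin S'),\qquad J_v(C)\ll\epsilon_v^m\quad(v\in S').
\end{equation}
For $v\notin S'$, the image of the support of $f_v^+$ lies in the box $\Lambda_v\subset\fc(K_v)$ given by $|\chi_i|\le e^{\omega_i(\mu_v)}$. At $v\in\Sigma$ the radii are enlarged by a constant factor. For $c\in\Lambda_v$ with $\Delta(c)\ne0$, put
$$\ell_v(c)=\log^+\bigl(e^{2\rho(\mu_v)}/|\Delta(c)|_v\bigr)/\log q_v .$$
Proposition \ref{orb}(i) and Lemma \ref{conv} give
\begin{equation}\label{Jreg}
J_v(c)\ll e^{\rho(\mu_v)}(2+\ell_v(c))^A .
\end{equation}
After rescaling $\Lambda_v$ to a unit box, $\Delta$ becomes a polynomial with bounded coefficients and one coefficient of size $\asymp1$. Hence
\begin{equation}\label{sub}
\vol\{\ell_v\ge j\}/\vol\Lambda_v\ll q_v^{-\max(1,\eta j)}\qquad(j\ge1).
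\end{equation}
For $v\notin\Sigma\cup S'$, the function $J_v$ is the density of the image of $f_v\,dg$ in $\fc(K_v)$. Its mean over $\Lambda_v$ is therefore $(1+O(q_v^{-2}))V_{\lambda_v}V_{\lambda'_v}e^{-\rho(\mu_v)}$. Let $\phi_v$ be $J_v$ divided by this mean, and let $\varpi$ be a uniformiser.

\begin{Lemma}\label{dens}
The value $\phi_v(c)$ depends only on $c$ modulo $\varpi^{\ell_v(c)+1}\Lambda_v$. If $\ell_v(c)=0$, then $\phi_v(c)=1+O(1/q_v)$. If $\mu_v=0$, then $\phi_v(c)=1+O(q_v^{-\eta})$ for all $c$.
\end{Lemma}

\begin{proof}
On a coset $gU_v$ in the support of $f_v$, the rescaled $\chi_i$ are integral regular functions on $U_v$. The Gram determinant of the $d\chi_i$ is a unit times $\Delta$. So the rescaled Jacobian has a maximal minor of valuation at most $\ell_v/2$, and Hensel's lemma gives the first claim.

If $\ell_v(c)=0$, the eigenvalues of $c$ have the valuations prescribed by $\mu_v$, and they are regular modulo $\varpi$ in the centraliser $M$ of $\mu_v$. We use parabolic descent to $M$. On the relevant fibre of $M(K_v)\to M(K_v)/M(K_v)^1$, the constant term of $f_v$ is $e^{\rho(\mu_v)}$ times the characteristic function of a central translate of $M(O_v)$. Indeed, $\mu_v$ is the only weight of the Satake transform in that fibre. Counting the points of a regular semisimple class of $M$ over the residue field gives $J_v(c)=e^{\rho(\mu_v)}(1+O(1/q_v))$.

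Let $\mu_v=0$. The fibres of $\G\to\fc$ over the residue field are irreducible, and the map is smooth at the regular elements, which are dense in each coset $Ns$ \cite{Ste}. By the Lang--Weil bound, the points with regular reduction contribute $1+O(q_v^{-1/2})$. The others contribute $O(q_v^{-1/e})$ by Lemma \ref{transfer}.
\end{proof}

\section{Rational points in a conjugacy class}

The next lemma follows the method of Stark \cite{Stark}; see \cite{CLZ} for a systematic treatment.

\begin{Lemma}\label{artin}
Let $E/K$ be a Galois extension of bounded degree and discriminant at most $R^A$. Let $\pi$ be a rational representation of its Galois group, of bounded dimension, containing the trivial representation $a$ times. Then the leading coefficient of $L(s,\pi)$ at $s=1$ is $\ll(\log R)^{-a}\prod_{q_v\le R^A}L_v(1,\pi)$.
\end{Lemma}

\begin{proof}
The function $\zeta_E$ has at most one zero $\beta$ within $\eta/\log R$ of $1$, and this zero is real and simple. For every subfield $E'$, the quotient $\zeta_E/\zeta_{E'}$ is entire. So the standard partial fraction formula for $\zeta'_{E'}/\zeta_{E'}$ and Artin induction give
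$$\frac{L'}{L}(s,\pi)+\frac a{s-1}=\frac{{\rm ord}_\beta L(s,\pi)}{s-\beta}+O(\log R),\qquad1<s\le s_0=1+\frac1{\log R}.$$
Artin $L$-functions are holomorphic at a simple zero of $\zeta_E$ \cite[Th.~3]{Stark}, so the right side is $\ge-O(\log R)$. Integrating, we bound the leading coefficient by $O((\log R)^{-a}L(s_0,\pi))$. Finally $L(s_0,\pi)$ is comparable with the truncated product.
\end{proof}

\begin{Lemma}\label{mass}
Let $\gamma\in C(K)$ be admissible, let $H$ be the identity component of its centraliser, and let $X=\G/H$. Pull $f$ and $\omega_C$ back to $X$. Then
$$\sum_{p\in X(K)}f(p)\ll\prod_{q_v\le R^A}\int_{X(K_v)}f_v^+|\omega_C| .$$
\end{Lemma}

\begin{proof}
If $q_v>R^A$, all admissible points are good at $v$. So their lifts lie in $\mathcal X(O_v)$, where $\mathcal X$ is the smooth model of $X$. At these places we replace $f_v^+$ by the characteristic function of $\mathcal X(O_v)$.

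Fix a compact neighbourhood $\Omega$ of the identity in $G_{V_K}$ such that $f(p)\le f^+(x^{-1}p)$ for $x\in\Omega$. Let $p\in X(K)$ be admissible. Its stabiliser $H'$ is an inner form of $H$, and is unimodular. We use Tamagawa measures, with convergence factors from the character module $\pi$ of $H$. Average over $\Omega$ and unfold. The contribution of $\G(K)p$ is then bounded by the integral of $f^+$ over the adelic orbit of $p$, times
$$\sup_y\ \vol\{h\in H'(K)\backslash H'(\mathbb A):\ hy\in\Gamma_p\Omega\},$$
where $\Gamma_p=\{g\in\G(K):g^{-1}p\text{ is admissible}\}$.

By Section 2, each element of $\Gamma_p$ is the product of an element of $H'(\bar K)$ and an element of bounded degree and height at most $R^A$. The characters in a suitable basis of the $K$-characters of $H'$ are bounded by a fixed power of the matrix norm. By the product formula, their adelic absolute values vary on the above set by a factor of at most $R^A$. So the set has volume $\ll\tau(H')(\log R)^a$, where $a$ is the rank of this basis and $\tau$ is the Tamagawa number.

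An adelic orbit contains at most $|\ker^1(K,H')|$ rational orbits, and $\tau(H')=|{\rm Pic}\,H'|/|\ker^1(K,H')|$ (see \cite{San,Ko}). These finite groups depend only on a root datum with Galois action, so they have bounded order. Summing over the orbits, we obtain the bound
$$(\log R)^aL^*(1,\pi)\prod_vL_v(1,\pi)^{-1}\int_{X(K_v)}f_v^+|\omega_C| ,$$
where $L^*$ is the leading coefficient. For $q_v>R^A$, Lang's theorem shows that the local factor is $1+O(q_v^{-2})$. Lemma \ref{artin} completes the proof.
\end{proof}

Let $\mathcal A$ be the component group of the centraliser of $\gamma$, and $\bar{\mathcal A}$ its quotient by the image of $Z(\G)$. Thus $\bar{\mathcal A}$ is the component group attached to $u$ in the adjoint group of $L$. By the tables in \cite{CM}, it is an elementary abelian $2$-group or one of $S_3,S_4,S_5$. We call $C$ \emph{ordinary} in the first case. The Galois action on $\bar{\mathcal A}$ is then trivial. Indeed, $L$ has at most one factor not of type $A$. If this factor is $D_4$ or exceptional, then $|\bar{\mathcal A}|\le2$. Otherwise its automorphisms come from an orthogonal or symplectic group, in which centralisers have abelian component groups.

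For classes as in Proposition \ref{orb}(iv), let $b(C)=\prod q_v^{-1/2}$, over the $v\notin\Sigma\cup S'$ with $\mu_v=0$ at which the valuation there is odd. For all other classes let $b(C)=1$.

\begin{Prop}\label{ordinary}
If $C$ is ordinary, then $\sum_{\gamma\in C(K)}f(\gamma)\ll b(C)R^{1+o(1)}\eps^m$.
\end{Prop}

\begin{proof}
Fix an admissible $\gamma_0\in C(K)$. Relative to $\gamma_0$, each $\gamma\in C(K)$ has an invariant $\xi\in H^1(K,\mathcal A)$. The elements with the same invariant as $\gamma$ lift to rational points of the variety $X$ attached to $\gamma$, so Lemma \ref{mass} applies to them.

Suppose that $f_v=1_{U_v}$ and $\gamma$ is good at $v$. Then the local factor is $1+O(1/q_v)$, by Lang's theorem and Proposition \ref{orb}(iii). At the $O(\log R/\log\log R)$ other places we use \eqref{J} and Proposition \ref{orb}(iv). Let $\Sigma'$ be the set of places where $f_v\ne1_{U_v}$ or $\gamma_0$ is not good. If $\xi$ ramifies at $v\notin\Sigma'$, then no point with invariant $\xi$ is good at $v$, and the local factor is $O(1/q_v)$. So $\xi$ contributes $\ll b(C)R^{1+o(1)}\eps^m/\Nm\mathfrak r$, where $\mathfrak r$ is the product of these places and $\Nm\mathfrak r\le R^A$.

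The group $\mathcal A$ is a central extension of a constant abelian group by a quotient of $Z(\G)$. By class field theory, $O(A^j)$ classes $\xi$ are unramified outside a given set of $j$ places. Hence each $\mathfrak r$ occurs $R^{o(1)}$ times, and we may sum over $\mathfrak r$.
\end{proof}

The remaining classes, which occur only in exceptional groups, are treated on average over the cells.

\begin{Prop}\label{nonab}
Let $R\ge2$. Sum $f(\gamma)$ over all $\gamma$ in classes that are not ordinary, and over all $\lambda,\lambda'$ with $\rho(\lambda)+\rho(\lambda')\le\log R$. The result is $\ll R+R^2\eps^d$.
\end{Prop}

\begin{proof}
Since $R^{m/d}\eps^m\le1+R\eps^d$, it suffices to bound the sum for each pair $(L,u)$ by $R^{1+\vartheta+o(1)}\eps^m$ with $\vartheta<m/d$. Let $\fn$ be the product of the $v\notin\Sigma$ with $\mu_v\ne0$. By \eqref{rad}, $\Nm\fn\le X:=R^{1/(h^\vee-1)}$. Each $\fn$ comes from $R^{o(1)}$ pairs of cells. Let $\fe$ be the product of the other places outside $\Sigma$ at which $\alpha(s)\equiv1$ for some $\alpha\notin\Phi_L$.

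The $K$-form $\bar{\mathcal A}$ of $S_j$ attached to $\gamma$ defines an \'etale algebra $E$ of degree $j$, which is unramified where $\gamma$ is good. Argue as in Proposition \ref{ordinary}. The elements of $C(K)$ with a given $E$ contribute $\ll R^{1+o(1)}\eps^m\prod\beta_v$. The product is over the $v\nmid\fn\fe$ outside $\Sigma\cup S'$ that ramify in $E$, and $\beta_v\ll1/q_v$ is the measure of the points of $C\cap U_v$ with algebra $E\otimes K_v$.

\emph{Let $j=3$.} Let $K'$ be the quadratic resolvent, $\fd$ its discriminant, and $h_3(K')$ the size of the $3$-torsion of its class group. By class field theory, the sum of $\prod\beta_v$ over all $E$ is
$$\ll R^{o(1)}\sum_{\Nm\fd\le R^A}h_3(K')\,\Nm\gcd(\fd,\fn\fe)/\Nm\fd .$$
By \cite{DW}, the sum of $h_3(K')$ over $\Nm\fd\le Z$ is $O(Z)$. If $s=1$, then $\fe=1$, and summation over $\fn$ gives $\vartheta=1/(h^\vee-1)$. This suffices, since $m/d$ is at least $5/14$, $29/78$, $47/133$, $83/248$ in $G_2$, $E_6$, $E_7$, $E_8$ respectively.

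If $s\ne1$, then $\G$ is $E_7$ or $E_8$, $L$ contains $E_6$, and $k=\dim Z(L)\le2$. Call a nonzero restriction of a root to $Z(L)^\circ$ \emph{large} if its multiplicity is at least $27$. The logarithmic heights of the $\alpha(s)$, $\alpha\in\Phi$, have sum at most $2\log R+O(1)$. Every restricted root is large or a sum of two large ones, and the heights of the distinct restricted roots sum to at most three times those of the large ones. Hence $\Nm\fe\ll R^{6/27}$. The monic polynomial whose zeros are the values of the large roots is defined over $K$ and determines $s$ up to finitely many choices. Each coefficient takes $\ll R^{2/27}$ values, so there are $\ll R^{2k/27}$ classes for each pair of cells. Thus we may take $\vartheta=2/(h^\vee-1)+(2k+6)/27$. For $k=1$ this is below $0.415$, while $m/d\ge\min(56/133,104/248)>0.419$. For $k=2$ it is below $0.44$, while $m/d\ge113/248>0.45$.

\emph{Let $j=4$ or $5$.} Then $s=1$, and $u$ is the even class $F_4(a_3)$ with $m=20$, or $E_8(a_7)$ with $m=104$. The degree two part of its Jacobson--Morozov grading is the space of pairs of ternary quadratic forms, or of quadruples of alternating $5\times5$ matrices. A generic element cuts out $j$ points with algebra $E$ \cite{WY}. By Rao's formula \cite{Rao}, $\beta_v$ is comparable with the volume of the integral elements of this space with algebra $E\otimes K_v$.

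Suppose that the discriminant $\fd$ of $E$ has valuation $i$ at $v$. Then the scheme cut out by the reduction of such an element is infinite or has at most $j-i$ geometric points. The densities of the splitting types computed in \cite{Bh} show that this condition has codimension at least $i$. So $\beta_v\ll q_v^{-i}$. There are $Z^{1+o(1)}$ algebras of degree at most $5$ with $\Nm\fd\le Z$ \cite{DW,CDO,BSW}. The sum of $\Nm\gcd(\fd,\fn^{j-1})/\Nm\fd$ over $\fn$ and $E$ is therefore $\ll X^{j-1}R^{o(1)}$. We get $\vartheta=3/8<20/52$ and $\vartheta=4/29<104/248$.
\end{proof}

\section{Counting conjugacy classes}\label{sec:count}

Let $w_i$ be the average of $\sum_v\omega_i(\mu_v)$ over the Galois orbit of the node $i$. These numbers are the coordinates of a dominant vector. Put
$$w=\sum_iw_i=\log R,\qquad t=\log(1/\eps),\qquad\kappa=\tfrac12\log(N_\lambda N_{\lambda'}).$$
By \eqref{rad} and the definition of $N_\lambda$,
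\begin{equation}\label{kappa}
w_i\ge2\kappa,\qquad w\ge2\kappa(h^\vee-1),\qquad\text{and }\ \kappa\le(1-\delta)w/2r\ \text{ in type }C .
\end{equation}

\begin{Lemma}\label{order}
The nodes, and the degrees $d_1,\dots,d_r$ of the basic invariants, can be numbered so that each Galois orbit of nodes is an interval $I=[j,j']$ with the following property. Let $v\in S'$, and fix the values of $\chi_1,\dots,\chi_{j-1}$. Then the values of $(\chi_i)_{i\in I}$ on $O_\epsilon$ are covered by $O(\epsilon_v^{d_j-d_{j'}})$ balls of radius $\epsilon_v^{d_{j'}}$.
\end{Lemma}

\begin{proof}
The basic invariants $p_i$ of $\log g$ are local coordinates on $\fc(K_v)$, and $p_i\ll\epsilon_v^{d_i}$ on $O_\epsilon$. Except in type $D$, we list the degrees in increasing order. It then suffices that the leading principal minors of $(\partial\chi_i/\partial p_k)$ at the origin are nonzero, for in that case each slice is a Lipschitz graph over $(p_j,\dots,p_r)$.

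\emph{Type $A$.} Put $n=r+1$. The sequence $0,w_1,\dots,w_r,0$ is concave. So we can list the nodes by increasing $w_i$, always taking one of the two outermost remaining nodes. The $\chi_i$ are the coefficients of the characteristic polynomial. A tangent vector that kills $j$ of them and $p_{j+1},\dots,p_r$ is a polynomial with at most $r-j$ terms and a zero of order $r-j$ at $1$. Such a polynomial vanishes.

\emph{Types $B$, $C$, $D$.} Let $\tau_i^{\pm1}$ be the standard eigenvalues. Put $y_i=\tau_i+\tau_i^{-1}-2$ and $\varphi(y)=\prod(y-y_i)$. The elementary symmetric function $e_j$ of the $y_i$ is $O(\epsilon_v^{2j})$. For a node $j$ that is not a spin node, $e_j$ is the orbit sum plus a constant and a combination of the preceding orbit sums.

In type $C$ we keep the natural order and replace $\chi_j$ by $e_j$, which does not change $\Lambda_v$. In type $B$ we put the spin node first. The square of its character is $\pm\varphi(-4)$, which involves every $e_j$, so the minors are nonzero. In type $D$ we put the two half-spin nodes first, and list the degrees as $2,r,4,6,\dots,2r-2$. Here $(\chi_1+\chi_2)^2=\pm\varphi(-4)$ and $(\chi_1-\chi_2)^2=\pm\varphi(0)$. Thus $\chi_1-\chi_2\ll\epsilon_v^r$, and for $r=4$ the same holds for $\chi_1-\chi_3$. Once $\chi_1,\chi_2,e_1,\dots,e_{j-1}$ are fixed, $e_j$ is an affine function of $e_{j+1},\dots,e_{r-1}$. This gives the claim.

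\emph{Exceptional types.} In Bourbaki's numbering we use the orders $(1,2)$ for $G_2$, $(4,1,3,2)$ for $F_4$, $(1,6,2,3,5,4)$ for $E_6$, $(7,1,2,6,\dots)$ for $E_7$, and $(8,1,7,2,\dots)$ for $E_8$. The derivative of $\chi_i$ along the invariant of degree $k$ is proportional to $\sum_{\nu\in W\omega_i}\nu^k$ modulo products of invariants. It is nonzero for $k=2$, which settles $G_2$. For the other degrees below it can be found by evaluating at one isotropic vector. Normalising the first column, we get the following matrices, whose rows correspond to the degrees shown and whose columns follow the above orders (nodes $1,2,3$ for $E_6$):
$$F_4\ (2,6,8):\left(\begin{smallmatrix}1&2&12\\1&-8&12\\1&16&-156\end{smallmatrix}\right),\qquad E_6\ (2,6,8):\left(\begin{smallmatrix}1&4&20\\1&-6&-10\\1&18&-106\end{smallmatrix}\right),$$
$$E_7\ (2,6,8,10):\left(\begin{smallmatrix}1&3&24&36\\1&-2&-16&36\\1&10&-88&-132\\1&-2&224&-444\end{smallmatrix}\right),\quad E_8\ (2,8,12,14):\left(\begin{smallmatrix}1&18&84&288\\1&-24&252&-1728\\1&216&-3348&9792\\1&-528&-4284&131328\end{smallmatrix}\right).$$
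(The last three rows for $E_8$ can also be read from the harmonic theta series, which are the cusp forms of weights $12,16,18$.) All leading minors are nonzero. In $E_6$ the diagram automorphism separates the odd degrees $5,9$ from the even ones, and $\sum_{\nu\in W\omega_1}\nu(\omega_1^\vee)^5=80/27\ne0$. This gives the remaining minors. In $E_7$ and $E_8$ the full matrix is invertible, so the remaining nodes can be ordered suitably.
\end{proof}

From now on we use this numbering, and put $x_j=w_j-d_jt$. Since $\sum d_j=m_0+r$, we have $e^{x_1+\dots+x_r}=R\eps^{m_0+r}$.

A Galois orbit $I=[j,j']$ gives one coordinate with values in a fixed extension $K_I$ of degree $|I|$. Suppose that all $x_i$ are positive. Given the earlier coordinates of an admissible point, this coordinate lies in one of $O(e^{x_j-x_{j'}})$ adelic boxes of volume $\asymp e^{|I|x_{j'}}$. These boxes differ only at $S'$, and their other components come from the $\Lambda_v$. Multiplication by an element of $K_I$ turns an adelic box into a cube of integers of bounded shape. So a box of volume $Z\ge1$ contains ${\rm const}\cdot Z(1+O(Z^{-\eta}))$ points of $K_I$. Of these, $\ll Z^{a/|I|}$ lie on a given subvariety of dimension $a$ and bounded degree. Hence such a subvariety contains $\ll e^{x_j+\dots+x_{j+a-1}}$ admissible values.

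We say that a set of admissible points \emph{saves} $y$ if it has $\ll R^{o(1)}e^{x_1+\dots+x_r-y}$ elements. Choosing the coordinates one orbit at a time, we get two rules for a subvariety $Y\subset\fc$ of bounded degree.
\begin{enumerate}
\item[(a)] If $Y$ has codimension $l$, it saves the sum of the $l$ smallest $x_j$.
\item[(b)] If $(\chi_1,\dots,\chi_k)$ has finite fibres on $Y$, then $Y$ saves $\sum_{j>k}x_j$. If also $\dim Y<k$, it saves a further $\min_{j\le k}x_j$.
\end{enumerate}

\begin{Prop}\label{count}
There is $\eta_0>0$ with the following property. If
\begin{equation}\label{range}
dt\le(1+\eta_0)(w+\kappa),
\end{equation}
then $x_j\ge\eta_0w$ for all $j$, and $\sum_Cb(C)\eps^{m(C)}\ll R^{1-\eta_0}\eps^d$. The sum is over the admissible classes $C\ne\{1\}$ that are not regular semisimple.
\end{Prop}

\begin{proof}
Fix $(L,u)$, and put $k=\dim Z(L)$ and $l=r-k\ge1$. The semisimple parts lie on a \emph{stratum} of dimension $k$ in $\fc$. We must show that it saves more than $(|\Phi_L^+|-m_u)t$, by a multiple of $w$. The quantities $x_j$, and the savings below, are continuous and homogeneous in $(w_i,\kappa,t)$ and nonincreasing in $t$. By compactness it suffices to prove strict inequalities when
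$$t=1,\qquad w+\kappa=d .$$
Then \eqref{kappa} gives $\kappa\le d/(2h^\vee-1)$ and $w\ge d':=d(2h^\vee-2)/(2h^\vee-1)$. The required inequality can also be written as $\kappa+\log(\text{number of points})<m$. Lower bounds for $w_i/w$ need only be tested on the edges of the Weyl chamber.

\emph{Strata of dimension $0$.} Here $s=1$ and $m\ge h^\vee-1$. Outside type $C$ we have $d<(h^\vee-1)(2h^\vee-1)$, so $\kappa<m$. In type $C$, \eqref{kappa} gives $\kappa<r=h^\vee-1$.

\emph{Strata of dimension $1$ in $B_r$, $D_r$, $E_6$, $E_7$, and the stratum $A_1^2\subset A_3$.} Write $s=\nu(\tau)$ with $\nu$ a primitive dominant cocharacter. A Galois automorphism acts on $s$ by an automorphism of $\Phi$ that sends $\nu$ to $\pm\nu$. So $\tau+\tau^{-1}-2\in K$, and this number lies in an adelic box of volume $\ll e^{w/\rho(\nu)-2}$. As $\kappa<m$, it suffices that $\kappa+w/\rho(\nu)<m+2$. The left side is at most $3d/(2h^\vee-1)$, since $\rho(\nu)\ge h^\vee-1$. We have $m\ge2r-1$, $2r-2$, $16$, $27$ in the four types. This proves the inequality, except for $B_2\subset B_3$ and $A_1^2\subset A_3$. There $\rho(\nu)=m=5$ and $\rho(\nu)=m=4$ respectively, and it holds again.

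\emph{Exceptional types.} The inverse Cartan matrices give the following lower bounds.
$$\begin{array}{c|l|l}
&w_j/w&x_j\\\hline
G_2&\frac13,\frac35&2,\ 1.2\\[2pt]
F_4&\frac18,\frac2{11},\frac14,\frac4{11}&4.1,\ 2.8,\ 4.2,\ 5.7\\[2pt]
E_6&\frac1{12},\frac1{12},\frac18,\frac16,\frac16,\frac14&4.21,\ 1.21,\ 3.32,\ 4.43,\ 3.43,\ 6.65\\[2pt]
E_7&\frac1{17},\frac2{27},\frac19,\frac2{17};\frac4{27},\frac3{17},\frac29&5.6,\ 3.5,\ 6.3,\ 5.2;\ 1.1,\ 8.8,\ 16.7\\[2pt]
E_8&\frac1{23},\frac2{29},\frac2{23},\frac3{29};\frac3{23},\frac4{29},\frac5{29},\frac6{29}&8.5,\ 8.8,\ 9.1,\ 11.2;\ 1.7,\ 9.6,\ 22,\ 32.4
\end{array}$$
After the semicolon we have matched the smallest ratio with the largest degree, and so on. This is the worst order for rule (a). For $l=1,2,\dots$, the number $|\Phi_L^+|$ is at most $1,3,6,12,20,36,63$ in type $E$, at most $1,4,9$ in $F_4$, and $1$ in $G_2$. Rule (a) settles all remaining strata.

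In the classical types we use the following fact. Consider monic polynomials with $k$ distinct variable roots of prescribed multiplicities. The first $k-i$ coefficients after the leading one, together with the values at $i$ fixed points that are not roots, determine such a polynomial up to finitely many choices. Indeed, the Jacobian of the power sums and the logarithms of the values is a Cauchy--Vandermonde determinant. We remove from the strata the points with an eigenvalue $-1$, which are not admissible.

\emph{Type $A$, $n=r+1\ge3$.} Here $d_j=j+1$, and the mean $\bar w=w/r\ge d'/r$ exceeds $n$. So $x_r>0$. Concavity gives $w\le w_1n(n-1)/2$, and with $\kappa\le w_1/2$ this gives $x_1>0$.

Let $2\le j\le n-2$, and suppose that the first $j$ nodes consist of $a$ nodes at the left end and $j-a$ at the right end. By concavity, the value at any other position $i$ is at most $w_j\min(i/a,(n-i)/(j-a))$. Summing gives $w\le w_j((n^2+j^2)/2j-1)$. Hence $w_j\ge2j(n^2-1)/(n^2+j^2-j)>j+1$.

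On a stratum there are $k+1$ distinct eigenvalues. The first $k$ coordinates fix their power sums with exponents in an interval of $k+1$ integers containing $0$, and the determinant is $1$. By Vandermonde's determinant, the fibres are finite. So the stratum saves $\sum_{j>k}x_j>l(l-1)/2$. If all multiplicities equal $e$, then $l=(k+1)(e-1)$ and $|\Phi_L^+|=le/2$. This saving is then enough, except for $A_1^2\subset A_3$.

Otherwise, the product of the eigenvalues of largest multiplicity is a nonconstant function on the stratum. Its value lies in $K_1$, and its valuations are bounded in terms of the $\mu_v$. So it takes $R^{o(1)}$ values, and rule (b) saves a further $x_i$ for some $i\le k$. As $|\Phi_L^+|\le l(l+1)/2$, we need
$$\sum_{j>k}(w_j-n)+x_i>l .$$
If $w_i\ge\bar w$, this follows from $x_i>n-i-1\ge l$. If $w_i<\bar w$, the mean of the $w_j$ with $j>k$ is at least $\bar w+(\bar w-w_i)/(r-i)$. Since $l\le r-i$ and $x_i>0$, the left side exceeds $l(\bar w-i-1)/(r-i)>l$.

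In types $B$, $C$, $D$, let $W_j$ be the sum of the first $j$ standard coordinates of the dominant vector. It is the number $w_i$ attached to $e_j$ when $j$ is not a spin node. The sequence $W_j$ is concave, and it is nondecreasing in the ranges used below.

\emph{Type $B$, $r\ge3$.} Here $x_1=W_r/2-2$ and $x_{j+1}=W_j-2j-2$. Testing on the edges gives $W_j>\min(4j,2r)$, so all of these are positive. Let $\bar W$ be the mean of $W_2,\dots,W_{r-1}$. We have $W_1+W_r\le2\bar W$ and $\kappa\le W_r/4$. So
$$r(2r+1)=(r-2)\bar W+W_1+W_r/2+\kappa<r\bar W .$$
For $k\ge2$, rule (b) saves $\sum_{j=k}^{r-1}(W_j-2j-2)>l^2\ge|\Phi_L^+|$.

\emph{Type $D$, $r\ge4$.} Here $x_{j+2}=W_j-2j-2$ and $w=W_1+\dots+W_{r-1}>2r(r-1)$. Testing on the edges gives $w_1,w_2>r$ and $W_j>\min(4j,2r)$. So all $x_j$ are positive. By concavity, the mean of $W_i,\dots,W_{r-2}$ exceeds $2r$ whenever $2\le i\le r-2$.

Let $k\ge2$. The first $k+1$ coordinates have finite fibres, which saves more than $l(l-1)$ if $l\ge2$. This suffices if $y^2\mid\varphi$, if $l\ge3$, or if $L$ has type $A_1^2$. If $y^2\nmid\varphi$, then $|\Phi_L^+|\le l(l+1)/2$ and already the first $k$ coordinates have finite fibres. For $k\ge3$ this saves more than $l(l+1)$.

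Only $A_2\subset D_4$ remains. There the saving is $W_1+W_2-10$, which exceeds $3$ if $W_1\ge5$. For triality forms $W_1\ge w/5>5$. In the other forms $\varphi=(y-a)^3(y-a')$ with $a,a'\in K$. If $W_1<5$, the logarithm of the number of points is at most $2(W_1-2)<6$, and $\kappa+6<9\le m$.

\emph{Type $C$.} By \eqref{kappa}, the mean of $W_1,\dots,W_r$ exceeds $2r$. So $x_j=W_j-2j>0$ by concavity, and rule (b) saves more than $l(l-1)$. Let $l_0$ be the order of $\varphi$ at $0$, and $i=l-l_0$. Then $|\Phi_L^+|\le l_0^2+i(i+1)/2$, which is at most $l(l-1)$ if $l_0,i\ge1$.

Let $l_0=0$. The admissible points lie in a product of boxes, so we may order the coordinates freely. The map $(e_1,\dots,e_{k-1},e_r)$ also has finite fibres. The mean of the two savings is $x_k/2+x_{k+1}+\dots+x_{r-1}+x_r/2$. By monotonicity and concavity it exceeds $2rl-l(r+k)=l^2$, which is enough.

Let $i=0$, so that $L$ has type $C_l$ and $|\Phi_L^+|=l^2$. If $u\ne1$, then $m_u\ge l$ and the saving $l(l-1)$ suffices. If $u=1$, we use the weight $b(C)$. Write the part of the ideal $(e_k)$ away from $\Sigma\cup S'$ and the support of $\mu$ as $\mathfrak a\mathfrak b^2$, with $\mathfrak a$ squarefree. It has norm $\ll e^{x_k}$, it determines $e_k$ up to $R^{o(1)}$ choices, and $b(C)=\Nm\mathfrak a^{-1/2}$. So the sum of $b(C)$ over $e_k$ is $\ll R^{o(1)}e^{x_k/2}$. The total saving is $x_k/2+\sum_{j>k}x_j>l(l-1)+(r-k)=l^2$.
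\end{proof}

\section{Pair correlation}

We now sum over the regular semisimple classes without losing a factor $R^{o(1)}$.

\begin{Prop}\label{regular}
If \eqref{range} holds, the sum of $f(\gamma)$ over the regular semisimple $\gamma\in\G(K)$ is $\ll V_\lambda V_{\lambda'}\eps^d$.
\end{Prop}

\begin{proof}
By Lemma \ref{mass}, \eqref{J} and \eqref{Jreg}, the class over $c\in\fc(K)$ contributes
$$\ll V_\lambda V_{\lambda'}R^{-1}\eps^{m_0}\,\Theta(c)\prod_v\phi_v(c),\qquad\Theta=\prod_{v\in\Sigma\setminus S'}(2+\ell_v)^A,$$
where the first product is over the $v\notin\Sigma\cup S'$ with $q_v\le R^A$.

Choose a random $c$ as follows. For each Galois orbit in turn, pick uniformly one of the boxes described in Section \ref{sec:count}, and then a uniform rational point in it. Every admissible point has probability $\gg(R\eps^{m_0+r})^{-1}$. So it suffices to show that $\Theta\prod\phi_v$, taken to be $0$ where $\Delta=0$, has bounded expectation.

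Since $x_j\ge\eta_0\log R$, the point $c$ is equidistributed in $\prod_{v\notin S'}\Lambda_v$. More precisely, a product of congruence classes and Archimedean cubes of relative volume $\beta\ge R^{-\eta}$ has probability $\beta(1+O(R^{-\eta}))$. By the product formula, $\sum_v\ell_v\log q_v\ll\log R$ when $\Delta\ne0$. Split each $\Lambda_v$, $v\in\Sigma\setminus S'$, into cubes of relative side a small negative power of $R$. The values of $\Theta$ at our points in a product of cubes are bounded by a constant times its infimum there. The integral of $\Theta$ is bounded by \eqref{sub}. So we may condition on the cubes and discard $\Theta$.

Write $\prod\phi_v=\Pi_1\Pi_2$, where $\Pi_1$ is the product over $q_v\le y=(\log R)^{1/4}$. Let $\mathfrak m$ be the product of the powers $v^{M+1}$ of these places, with $M=[(\log R)^{1/2}]$. Then $\Nm\mathfrak m=R^{o(1)}$. We claim that $\Pi_2^2$ has bounded expectation, conditionally on any class modulo $\mathfrak m$.

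This claim suffices. On the event that $\ell_v\le M$ at all these places, Lemma \ref{dens} shows that $\Pi_1$ is a function modulo $\mathfrak m$, and its mean is at most $1+o(1)$. The complementary event is a union of classes of total probability $\ll y2^{-\eta M}$, and on it $\Pi_1\le(\log R)^{O(y)}$.

To prove the claim, put $Y_v=(\phi_v-1)1_{\ell_v=0}$ and $\fe=\prod_{q_v>y}v^{\ell_v}$. By Lemma \ref{dens} and \eqref{Jreg},
$$\Pi_2\le\exp\Bigl(\sum Y_v\Bigr)\,g(\fe).$$
Here $g$ is multiplicative, with $g(v^j)=(1+j)^A$ if $\mu_v\ne0$ and $g(v^j)=1+Aq_v^{-\eta}$ if $\mu_v=0$. We bound the fourth moment of each factor. Note that the sum of $1/q_v$ over $q_v>y$ with $\mu_v\ne0$ is bounded, since there are $O(\log R)$ such places.

We have $Y_v\ll1/q_v$, so $\exp(4\sum Y_v)\le(\log R)^{A_1}$ for some $A_1$. Fix a large $A_2$. The places with $\mu_v\ne0$, with $q_v\le(\log R)^{A_2}$, or with $q_v$ above a small power of $R$, contribute $O(1)$ to the sum. For the others, the mean of $Y_v$ over $\Lambda_v$ is $O(q_v^{-1-\eta})$, because $\phi_v$ has mean $1$. By equidistribution modulo two primes, their sum has second moment $\ll(\log R)^{-\eta A_2}$. For large $A_2$, Chebyshev's inequality bounds the expectation of $\exp(4\sum Y_v)$.

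For $g$ we use a device of Landreau \cite{Lan}. The ideal $\fe$ is a product of boundedly many primes and boundedly many ideals of norm at most $R^{\eta'}$, for any fixed $\eta'>0$. The function $g$ is submultiplicative and bounded on primes. So $g(\fe)^4\ll g(\fd)^A$ for some $\fd\mid\fe$ of norm at most $R^{\eta'}$. Write $g^A=1*g'$, where $g'\ge0$. By equidistribution and \eqref{sub}, the expectation of $g(\fe)^4$ is
$$\ll\sum_{\Nm\fd\le R^{\eta'}}g'(\fd)\,{\rm Prob}(\fd\mid\fe)\ll\prod_{\mu_v=0}\bigl(1+O(q_v^{-1-\eta})\bigr)\prod_{\mu_v\ne0,\ q_v>y}\bigl(1+O(1/q_v)\bigr)\ll1 .\qedhere$$
\end{proof}

For a finite union $B$ of cells, put $\mathcal Z(B)=1+\sum_{B_\lambda\subset B}e^{-\eta_0\rho(\lambda)}/N_\lambda$.

\begin{Theorem}\label{pair}
Let $B,B'\subset G_{S^c}$ be finite unions of cells, of volumes $V,V'$. Then
\begin{equation}\label{eq:pair}
\sum_{\gamma\in\G(K)\cap O_\epsilon}\vol(B\cap B'\gamma^{-1})\ll VV'\eps^d+\bigl(VV'\mathcal Z(B)\mathcal Z(B')\bigr)^{1/2}.
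\end{equation}
\end{Theorem}

\begin{proof}
The identity contributes at most $(VV')^{1/2}$. The classes that are not ordinary are covered by Proposition \ref{nonab} with $R\asymp(VV')^{1/2}$.

Consider the other elements, for one pair of cells. If \eqref{range} holds, they contribute $\ll V_\lambda V_{\lambda'}\eps^d$ by Propositions \ref{ordinary}, \ref{count} and \ref{regular}. If it fails, enlarge the $\epsilon_v$ until equality holds. The resulting bound is
$$\ll V_\lambda V_{\lambda'}(Re^\kappa)^{-1-\eta_0}\ll(V_\lambda V_{\lambda'})^{1/2}R^{-\eta_0/2}(N_\lambda N_{\lambda'})^{-1/2}.$$
Now sum over the cells and apply the Cauchy--Schwarz inequality.
\end{proof}

The Euler product $\sum_\lambda e^{-\eta_0\rho(\lambda)}/\rad\lambda$ converges. So $\mathcal Z(B)\ll1$ whenever $N_\lambda=\rad\lambda$ on $B$, and in particular outside type $C$. In type $C$ we have $N_\lambda\ge(\rad\lambda)^{1-\delta}$. Hence $\mathcal Z(B)\ll V^\delta$ always, and $\mathcal Z(B)\ll1$ if $\sigma\le1-\delta$.

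\section{Group varieties}

Let $\height(\lambda)$ be the supremum of the height on $B_\lambda$, where we use only the places of $S^c$. The height is comparable with $\height(\lambda)$ on the whole cell. Let $B(h)$ be the union of the cells with $\height(\lambda)\le h$, and $V(h)$ its volume.

\begin{Lemma}\label{growth}
If $S$ or $S^c$ is finite, then $V(2h)\ll V(h)$ for large $h$. If $S$ is finite and $\G$ has type $C$, there are sets $B^*(h)\subset B(h)$ of volume $\gg V(h)$, any two of which satisfy \eqref{eq:pair} with $\mathcal Z$ replaced by $1$.
\end{Lemma}

\begin{proof}
We have $\log\height(\lambda)=\sum_v\mathsf h(\lambda_v)+O(1)$, where $\mathsf h$ is the maximum of the weights of the given representation. Suppose that $S^c$ is finite. Replace a large $\lambda$ by a cell at bounded distance from $(1-A/|\lambda|)\lambda$. This divides the height by at least $2$, changes the volume by a bounded factor, and is boundedly many to one. So $V(2h)\ll V(h)$.

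Suppose that $S$ is finite. Let $a$ be the maximum of $(2\rho(\nu)+1)/\mathsf h(\nu)$ over the nonzero dominant $\nu$ in the coroot lattice. It is attained on a finite set $\mathcal M$, which consists of $b$ Galois orbits, say. The Euler product $\sum_\lambda V_\lambda\exp(-s\sum\mathsf h(\lambda_v))$ is the product of the Dedekind zeta functions $\zeta_{K_\nu}(s\mathsf h(\nu)-2\rho(\nu))$ attached to these orbits and a product that converges absolutely beyond $s=a$. Delange's Tauberian theorem gives $V(h)\asymp h^a(\log h)^{b-1}$.

Now let $\G$ have type $C$. Suppose first that $\mathcal M$ contains some $\nu\ne\theta^\vee$, so that $\rho(\nu)>r$. The cells in which $\nu$ does not occur have total volume $\ll h^a(\log h)^{b-2}$, or $\ll h^{a-\eta}$ if $b=1$. Summing over the set of places at which $\nu$ occurs, we see that the cells for which this set has norm at most $h^\beta$ make up a proportion $O(\beta)+o(1)$ of $B(h)$. Fix a small $\beta$. On the other cells $\rho(\lambda)\ge r\log\rad\lambda+\beta\log h$, while $\rho(\lambda)\ll\log h$. So $N_\lambda=\rad\lambda$ there if $\delta$ is small, and we take their union for $B^*(h)$.

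Suppose finally that $\mathcal M=\{\theta^\vee\}$. Then $V(h)\asymp Q^{2r+1}$, where $Q\asymp h^{1/\mathsf h(\theta^\vee)}$. We keep only the cells with $\lambda_v=\theta^\vee\log q_v$ on the divisors of a squarefree ideal $\fn$ with $Q/2<\Nm\fn\le Q$, and $\lambda_v=0$ elsewhere. Their volume is $\asymp V(h)$.

The group $\G$ acts on a $K$-space $\mathcal V$ of dimension $2re$ and preserves a nondegenerate bilinear form. Here either $e=1$, or $e=2$ and $\mathcal V$ is a space over a quaternion division algebra. An element $g$ of our cells defines norms $\max(\|\xi\|_v,\|g_v\xi\|_v)$ on $\mathcal V$, with $g_v=1$ for $v\in S$. The associated lattice has covolume $\asymp Q^e$. Let $B^*(h)$ be the set of $g$ for which every nonzero vector has height at least $\beta Q^{1/2r}$ in these norms.

A shorter vector spans a line (over the quaternion algebra if $e=2$) whose Pl\"ucker height in these norms is $\ll\beta^eQ^{e/2r}$. This height is comparable with the usual one times $\Nm\fd$, for some $\fd\mid\fn$. At the places dividing $\fn/\fd$, the line reduces into a hyperplane that depends on $g_v$ and is uniformly distributed. This has probability at most $\Nm(\fd/\fn)^e$. The number of lines of usual height at most $Z$ is $\ll Z^{2r}$ \cite{FMT}. So the excluded proportion of a cell is
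$$\ll\sum_{\fd\mid\fn}\bigl(\beta^eQ^{e/2r}/\Nm\fd\bigr)^{2r}(\Nm\fd/Q)^e=\beta^{2re}\sum_{\fd\mid\fn}\Nm\fd^{\,e-2r}.$$
If $e<2r$, this is small on average over $\fn$ when $\beta$ is small. If $e=2r$, there is only one line, and nothing is excluded for small $\beta$. Thus $\vol B^*(h)\gg V(h)$.

For $g\in B^*(h)$, Minkowski's second theorem gives a basis of $\mathcal V$ of height $\ll Q^{1/2r}$. Suppose that $g\gamma\in B^*(h')$, where $1\ne\gamma\in\G(K)\cap O_\epsilon$. Choose vectors $\xi,\xi'$ from the two bases such that
$$\langle\xi,(\gamma-1)\xi'\rangle=\langle g\xi,g\gamma\xi'\rangle-\langle\xi,\xi'\rangle\ne0 .$$
The product formula gives $\eps(QQ')^{1/2r}\gg1$, that is, $\eps^d(VV')^{1/2}\gg1$. Let $V\le V'$. The same inequality with $h=h'$ shows that, for fixed $g$, the elements $\gamma$ are separated at scale $V'^{-1/d}$. So there are $\ll1+V'\eps^d$ of them. If some $\gamma\ne1$ occurs, then $V'\eps^d\gg1$, and the required bound follows.
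\end{proof}

\subsection*{Proof of Theorems \ref{main1} and \ref{main2}}
As $\G(K)$ is discrete in $G_{V_K}$, the set $D\times B_\lambda$ contains $O(V_\lambda)$ rational points. So \eqref{div} implies that
\begin{equation}\label{div2}
\sum_\lambda V_\lambda\,\psi_S(c\,\height(\lambda))^\alpha=\infty\quad\text{for every }c\ge1.
\end{equation}
In Theorem \ref{main1} we get this with $\alpha=d$ for one $c>0$. Lemma \ref{growth} and partial summation then give it for all $c$. We show that \eqref{div2} implies full measure. Note that it forces $G_{S^c}$ to be noncompact, so $\G(K)$ is dense in $G_S$ by strong approximation \cite[\S7.4]{PR}.

Let $S'$ contain all places with $\psi_v\ne1$. As $S'$ can be taken arbitrarily large, it suffices to treat the $x$ with $x_v\in U_v$ for $v\in S\setminus S'$. By a diagonal argument, there is a nondecreasing function $M(h)\to\infty$ such that the functions
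$$\epsilon_v(h)=\psi_v(hM(h))/M(h),\qquad v\in S',$$
satisfy $\sum_\lambda V_\lambda\,\eps(\height(\lambda))^\alpha=\infty$. Let $h_1<h_2<\cdots$ be the heights at which $V(h)$ first reaches or passes a power of $2$, omitting finitely many. Put $V_i=V(h_i)$, $\eps_i=\eps(h_i)$ and $O_i=O_{\epsilon(h_i)}$. The $V_i$ lie in distinct dyadic intervals. The cells with $h_i\le\height(\lambda)<h_{i+1}$ have volume at most $2V_i$. So $\sum V_i\eps_i^\alpha=\infty$.

Let $B_i=B^*(h_i)$ if $S$ is finite and $\G$ has type $C$, and $B_i=B(h_i)$ otherwise. On the space $\Upsilon=G_{V_K}/\G(K)$ of finite volume, define
$$F_i(g)=|\{\gamma\in\G(K):\ g\gamma\in O_i\times B_i\}| .$$
Then $\int F_i\asymp a_i:=V_i\eps_i^d$. For $i\le j$, unfolding gives
$$\int F_iF_j\ll\eps_j^d\sum_{\gamma\in\G(K)\cap O_i^{-1}O_j}\vol(B_i\cap B_j\gamma^{-1}).$$
Leave aside the case of type $C$ with $S$ infinite and $\sigma=1$. Then Theorem \ref{pair} and Lemma \ref{growth} give
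$$\int F_iF_j\ll a_ia_j+a_j(V_i/V_j)^{1/2}.$$
Since $\sum a_i=\infty$, we get $\int(\sum_{i\le k}F_i)^2\ll(\sum_{i\le k}a_i)^2$ for large $k$. By the Paley--Zygmund inequality, $\sum F_i=\infty$ on a set of positive measure.

In the remaining case $\alpha>d$. If $\delta$ is small, then $a_i\ge V_i^\delta$ for infinitely many $i$. For these $i$, Theorem \ref{pair} gives $\int F_i^2\ll a_i^2+a_iV_i^\delta\ll a_i^2$. So the sets $\{F_i>0\}$ have measure bounded below, and we reach the same conclusion.

Let $\mathcal E$ be the set of $x\in G_{S'}$ with the following property. For some constant $c$ and infinitely many $i$, there is $z\in\G(K)$, integral at $S\setminus S'$, with
$$\height(z)\le ch_i,\qquad\|x_v-z\|_v\le c\,\epsilon_v(h_i)\quad(v\in S').$$
By strong approximation, every point of $\Upsilon$ has a representative $g$ with $g_v\in U_v$ for $v\in S\setminus S'$. If $\sum F_i(g)=\infty$, then $g_{S'}^{-1}\in\mathcal E$. So $\mathcal E$ has positive measure. It is invariant under the group of rational points integral at $S\setminus S'$, which is dense in $G_{S'}$. Hence $\mathcal E$ has full measure.

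For $x\in\mathcal E$ and large $i$ we have $M(h_i)\ge c$, and therefore $\|x_v-z\|_v\le\psi_v(\height(z))$ for $v\in S'$. The same inequality is automatic on $S\setminus S'$. If $x$ is not rational, infinitely many distinct $z$ occur. This completes the proof. \qed

\section{Hausdorff dimension}\label{sec:h}

\subsection*{Proof of Theorem \ref{main3}}
In the convergence case, the balls of radius $\psi(\height(z))$ provide the required covers. In the divergence case $\Gamma$ is dense in $G_{S'}$, so we may assume that $\psi(h)\to0$. Put $d_0=d\sum_{v\in S'}r_v$. Locally, Haar measure on $G_{S'}$ is comparable with Hausdorff $d_0$-measure, and a ball of radius $\beta$ has measure $\asymp\beta^{d_0}$.

Apply Theorem \ref{main1} with $\psi_v=\psi^{r_vs/d_0}$ for $v\in S'$ and $\psi_v=1$ otherwise, and restrict to the points that are integral at $S\setminus S'$. It shows that almost every point of $G_{S'}$ lies in infinitely many of the balls of radius $\psi(\height(z))^{s/d_0}$ centred at the points $z\in\Gamma$. We now use the Mass Transference Principle \cite[Th.~3]{BV}, in the local form explained in \cite[\S5]{GGN}. It shows that the limit superior of the balls of radius $\psi(\height(z))$ has the same $s$-measure in any ball as the ball itself. This measure is infinite because $s<d_0$. \qed

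{\small
\begin{thebibliography}{99}
\bibitem{AJ} E. Assing and S. Jana, On the spectral aspect density hypothesis and application, arXiv:2504.12150.
\bibitem{BV} V. Beresnevich and S. Velani, A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures, Ann. of Math. 164 (2006).
\bibitem{Bh} M. Bhargava, Higher composition laws III, IV, Ann. of Math. 159 (2004) and 167 (2008).
\bibitem{BSW} M. Bhargava, A. Shankar and X. Wang, Geometry-of-numbers methods over global fields I, arXiv:1512.03035.
\bibitem{BRS} J. Bourgain, Z. Rudnick and P. Sarnak, Spatial statistics for lattice points on the sphere I, Bull. Iranian Math. Soc. 43 (2017).
\bibitem{CLZ} P. Cho, R. Lemke Oliver and A. Zaman, Effective Brauer--Siegel theorems for Artin $L$-functions, arXiv:2510.02309.
\bibitem{Cl} L. Clozel, Orbital integrals on $p$-adic groups: a proof of the Howe conjecture, Ann. of Math. 129 (1989).
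\bibitem{CDO} H. Cohen, F. Diaz y Diaz and M. Olivier, Enumerating quartic dihedral extensions of $\Q$, Compositio Math. 133 (2002).
\bibitem{CM} D. Collingwood and W. McGovern, Nilpotent orbits in semisimple Lie algebras, Van Nostrand Reinhold, 1993.
\bibitem{DW} B. Datskovsky and D. Wright, Density of discriminants of cubic extensions, J. reine angew. Math. 386 (1988).
\bibitem{FKMS} L. Fishman, D. Kleinbock, K. Merrill and D. Simmons, Intrinsic Diophantine approximation on quadric hypersurfaces, J. Eur. Math. Soc. 24 (2022).
\bibitem{FGN} M. Fr\k{a}czyk, A. Gorodnik and A. Nevo, Automorphic density estimates and optimal approximation exponents, arXiv:2402.15875.
\bibitem{FHMM} M. Fr\k{a}czyk, G. Harcos, P. Maga and D. Mili\'cevi\'c, The density hypothesis for horizontal families of lattices, arXiv:2007.13961.
\bibitem{FMT} J. Franke, Yu. Manin and Yu. Tschinkel, Rational points of bounded height on Fano varieties, Invent. Math. 95 (1989).
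\bibitem{FLN} E. Frenkel, R. Langlands and B. C. Ng\^o, Formule des traces et fonctorialit\'e: le d\'ebut d'un programme, Ann. Sci. Math. Qu\'ebec 34 (2010).
\bibitem{GGN} A. Ghosh, A. Gorodnik and A. Nevo, Metric Diophantine approximation on homogeneous varieties, Compositio Math. 150 (2014); arXiv:1205.4426.
\bibitem{JK} S. Jana and A. Kamber, Optimal Diophantine exponents for ${\rm SL}(n)$, arXiv:2211.05106.
\bibitem{Ko} R. Kottwitz, Tamagawa numbers, Ann. of Math. 127 (1988).
\bibitem{Lan} B. Landreau, A new proof of a theorem of van der Corput, Bull. London Math. Soc. 21 (1989).
\bibitem{Lang} S. Lang, Report on Diophantine approximations, Bull. Soc. Math. France 93 (1965).
\bibitem{Oe} J. Oesterl\'e, R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\Z_p^N$, Invent. Math. 66 (1982).
\bibitem{PR} V. Platonov and A. Rapinchuk, Algebraic groups and number theory, Academic Press, 1994.
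\bibitem{Rao} R. Ranga Rao, Orbital integrals in reductive groups, Ann. of Math. 96 (1972).
\bibitem{San} J.-J. Sansuc, Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres, J. reine angew. Math. 327 (1981).
\bibitem{SX} P. Sarnak and X. Xue, Bounds for multiplicities of automorphic representations, Duke Math. J. 64 (1991).
\bibitem{dS} N. de Saxc\'e, Groupes arithm\'etiques et approximation diophantienne, memoir, 2021.
\bibitem{ST} S. W. Shin and N. Templier, Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions, with appendices by R. Kottwitz and by R. Cluckers, J. Gordon and I. Halupczok, Invent. Math. 203 (2016).
\bibitem{Stark} H. Stark, Some effective cases of the Brauer--Siegel theorem, Invent. Math. 23 (1974).
\bibitem{Ste} R. Steinberg, Regular elements of semisimple algebraic groups, Publ. Math. IH\'ES 25 (1965).
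\bibitem{WY} D. Wright and A. Yukie, Prehomogeneous vector spaces and field extensions, Invent. Math. 110 (1992).
\end{thebibliography}}

\end{document}
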